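\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
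\newcommand{\N}{\mathrm N}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\title{Stark units and cyclotomic extensions of quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zhang recently proved the integral rank-$1$ abelian Stark conjecture for cyclotomic extensions of complex cubic fields. We prove it for cyclotomic extensions of quartic fields, under a weaker hypothesis on the set $S$. A relative theorem for quartic extensions reduces the main case to non-cyclotomic extensions of the cubic resolvent. We construct Stark units in all abelian extensions of that field, starting from a convolution identity for special values of meromorphic cocycles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
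\tableofcontents

\section{Introduction}

Let $K/k$ be a finite abelian extension of number fields, and put $W_K:=|\mu(K)|$. Let $S$ be a finite set of places of $k$ with $|S|\ge3$ that contains the archimedean and the ramified places. Let $w$ be a place of $K$ over an archimedean place $v$ that splits completely. At complex places $|\cdot|_w$ is the square of the usual absolute value. For $x\in K^\times$ and a character $\chi$ of $\Gal(K/k)$, write
\[
 \cR_w(x,\chi):=\sum_{\sigma\in\Gal(K/k)}\chi(\sigma)\log|x^\sigma|_w .
\]
The integral rank-$1$ abelian Stark conjecture for $(K/k,S)$ at $w$ (\cite{Stark}, \cite[IV.2.2]{Tate}) asks for a \emph{Stark unit}, namely an $\epsilon\in\cO_K^\times$ such that
\begin{enumerate}
\item $\cR_w(\epsilon,\chi)=-W_KL_S'(0,\chi)$ for all $\chi$;
\item $|\epsilon|_{w'}=1$ for all places $w'\nmid v$; and
\item $K(\epsilon^{1/W_K})$ is abelian over $k$.
\end{enumerate}

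Stark \cite{Stark} settled the cases where $k$ is $\Q$ or imaginary quadratic. If two places of $S$ split completely, one can take $\epsilon=1$. So the problem concerns fields that are totally real or \emph{almost totally real}, meaning that they have exactly one complex place.

Over real quadratic fields, Radchenko--Wheeler \cite{RW} proved that the conjectural units are algebraic; a subsequent proof of (1) and (2) is reported in \cite[Section~1]{Zhang}. Over complex cubic fields, Bergeron--Charollois--Garc\'ia \cite{BCG} expressed $L_S'(0,\chi)$ through elliptic gamma values and conjectured that these are units; see also Morain \cite{Morain} and Gray \cite{Gray}. Zhang \cite[Theorem~A]{Zhang} proved the Stark conjecture when $k$ is complex cubic, $K/k$ is \emph{cyclotomic} (that is, $K\subset k\Q^\ab$), and $S$ contains all places above the primes ramified in $K/\Q$.

\subsection{The Stark conjecture over quartic fields}

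Our main result carries Zhang's theorem to degree $4$.

\begin{maintheorem}\label{thm:A}
Let
\begin{itemize}
\item $k$ be a quartic number field;
\item $K/k$ be a finite cyclotomic extension, and $L:=K\cap\Q^\ab$;
\item $S$ be a finite set of at least three places of $k$, containing the archimedean places and the places above the primes ramified in $L/\Q$; and
\item $w$ be a place of $K$ over an archimedean place of $k$ that splits completely.
\end{itemize}
Then $(K/k,S)$ has a Stark unit at $w$.
\end{maintheorem}

Primes that ramify in $k$ but not in $L$ need not lie below $S$. The condition on $S$ is exactly the one in the conjecture if every prime ramified in $L$ is unramified in $k$ or has ramification index at least $5$ in $L$.

\subsection{Relative Stark over quartic extensions of the base field}

Suppose that $k/k_0$ is quartic and that its Galois closure has group $S_4$. The stabilizers of the partition $\{1,2\}\cup\{3,4\}$ and of the subset $\{1,2\}$ have fixed fields $F\subset M$, of degrees $3$ and $6$ over $k_0$. The field $F$ is the cubic resolvent. It is almost totally real if $k$ is. The following is the quartic counterpart of \cite[Theorem~C(i)]{Zhang}.

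\begin{maintheorem}\label{thm:B}
Let
\begin{itemize}
\item $k_0$ be totally real, and $k/k_0$ be an almost totally real quartic extension with group $S_4$;
\item $K/k$ be finite with $K\subset k\cdot k_0^\ab$, and $L:=K\cap k_0^\ab$;
\item $S_0$ be a finite set of at least two places of $k_0$, containing the archimedean places and those ramified in $L$;
\item $S$ be the set of places of $k$ above $S_0$; and
\item $S_F$ be the set of places of $F$ that lie above $S_0$ or ramify in $M$.
\end{itemize}
If $(ML/F,S_F)$ has a Stark unit above the complex place of $F$, then $(K/k,S)$ has one above the complex place of $k$.
\end{maintheorem}

In Zhang's setting the resolvent is imaginary quadratic, and elliptic units supply the input. Here, for $k_0=\Q$, the resolvent is complex cubic and $ML/F$ is never cyclotomic. So neither \cite{Stark} nor \cite{Zhang} applies, and we have to prove the input ourselves.

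\begin{maintheorem}\label{thm:C}
Let $F$ be a complex cubic field and $H/F$ a finite abelian extension. Let $S$ be a finite set of at least three places of $F$, containing the archimedean and the ramified places. Then $(H/F,S)$ has a Stark unit at every place above the complex place of $F$.
\end{maintheorem}

\begin{remark}
We do not treat non-cyclotomic extensions of quartic fields, or sets $S$ smaller than those in Theorem~\ref{thm:A}. For $k_0\ne\Q$, Theorem~\ref{thm:B} remains conditional, since our construction needs the unit group of $F$ to have rank $1$.
\end{remark}

\subsection{Proof overview and organization}

In Section~\ref{sec:cocycles} we attach complex numbers to ray classes of a complex cubic field. They are values at fixed points of meromorphic cocycles, which may be viewed as trivializations of the gerbe of Felder--Henriques--Rossi--Zhu \cite{FHRZ}. We normalize them by norm invariance, as Kato \cite[Proposition~1.3]{Kato} does for theta functions. Their absolute values come from the limit formula of \cite{BCG}.

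In Section~\ref{sec:identity} we prove a finite quadratic identity among such values. The strategy of finding finite identities by residue calculus and deducing algebraicity from valuations is due to Radchenko--Wheeler \cite{RW}; see also \cite{GRW}. Our identity resembles a degenerate case of Spiridonov's elliptic beta integral \cite{Spi}, and we prove it directly.

In Section~\ref{sec:cubic} we reduce the identity modulo suitable primes. This gives a Frobenius congruence, a reciprocity law and Theorem~\ref{thm:C}. Section~\ref{sec:quartic} proves Theorems~\ref{thm:B} and~\ref{thm:A}. Its use of Stickelberger elements follows Zhang.

We use three formal properties of the conjecture \cite[IV.3]{Tate}. It does not depend on the choice of $w\mid v$, it persists when $S$ is enlarged, and it passes from $K$ to intermediate fields.

\section{Meromorphic cocycles for complex cubic fields}\label{sec:cocycles}

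In Sections~\ref{sec:cocycles}--\ref{sec:cubic}, $F\subset\C$ is a complex cubic field with real embedding $\rho$. Let $\eta_0$, with $\rho(\eta_0)>1$, generate the group of units that are positive under $\rho$. A \emph{level} is a power $\eta=\eta_0^m$ with $m\ge1$.

For a fractional ideal $\Lambda$, put $X=X_\Lambda:=F/\Lambda$, and let $X[\fc]$ be its $\fc$-torsion. Let $\Pi(\Lambda,\eta)$ be the group of maps $w\mapsto\eta^nw+\lambda$ of $\C$, with $n\in\Z$ and $\lambda\in\Lambda$. We regard $\lambda$ and $\eta$ as elements of this group.

\subsection{Cocycles and their values}

Identify $F\otimes\R$ with $\R\times\C$. Call a $\Q$-linear form $a\colon F\to\Q$ \emph{positive} if its $\R$-linear extension has $a(1,0)>0$. A nonzero form is $\mathrm{Tr}(\theta\,\cdot)$ for some $\theta\in F^\times$, and then $a(1,0)=\rho(\theta)\ne0$. Hence one of $\pm a$ is positive, and $\Lambda\cap\ker a$ is a lattice in $\C$. A \emph{half-space} is a subset $\{a\le t\}$ or $\{a<t\}$ of $F$ with $a$ positive.

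A \emph{divisor} is a finitely supported function $D\colon X\to\Z$, also viewed as a function on $F$. It is \emph{balanced} if $\sum_{z\in X}D(z)=0$ and $\sum_{z\in X}D(z)z=0$. A function on $F$ is \emph{locally finite} if its support meets each bounded subset of $\C$ in a finite set. For half-spaces $\cH,\cH'$, the function $D(\one_\cH-\one_{\cH'})$ is locally finite, because its support lies in a lattice of $\R\times\C$ and between the graphs of two affine functions on $\C$.

\begin{definition}
Let $D$ be an $\eta$-invariant divisor. A \emph{cocycle of level $\eta$ with divisor $D$} consists of a function $\Delta\colon F\to\Z$ with $\Delta-D\one_\cH$ locally finite, and meromorphic functions $j_h\neq0$ on $\C$ for $h\in\Pi(\Lambda,\eta)$, with zeros and poles in $F$, such that
\[
 j_{gh}(w)=j_g(hw)j_h(w),\qquad \ord_zj_h=\Delta(z)-\Delta(hz).
\]
We identify $(j,\Delta)$ with $(j_h\cdot f/(f\circ h),\ \Delta+\operatorname{div}f)$ for every meromorphic $f$ with zeros and poles in $F$, and speak of \emph{classes}.
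\end{definition}

The classes form a group. By Weierstrass's theorem, we may take $\Delta=D\one_\cH$ for any given $\cH$. For $z\in F$ with $(\eta-1)z\in\Lambda$, put $h_z(w):=\eta(w-z)+z$. Then $j_{h_z}$ has order $0$ at $z$, and we define the \emph{value}
\[
 u_j(z;\eta):=\eta^{\Delta(z)}j_{h_z}(z)\in\C^\times .
\]
The function $f/(f\circ h_z)$ takes the value $\eta^{-\ord_zf}$ at $z$, so $u_j(z;\eta)$ depends only on the class. The relation $j_{h_{z+\lambda}}(w+\lambda)j_\lambda(w)=j_\lambda(h_zw)j_{h_z}(w)$ shows in the same way that it depends only on $z\in X[\eta-1]$. Restricting $j$ defines $u_j(z;\eta^n)$ on $X[\eta^n-1]$. On $X[\eta-1]$ this equals $u_j(z;\eta)^n$.

\begin{lemma}\label{lem:exist}
\begin{enumerate}[(i)]
\item The classes of level $\eta$ with divisor $0$ form the group $\Hom(\Pi(\Lambda,\eta),\C^\times)$. The values of such a class are a constant times a character of $X[\eta-1]$.
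\item Let $D$ be balanced and $\eta$-invariant. Let $a$ be positive, with $a(\Lambda)=\Z$ and $a(\operatorname{supp}D)\subset t+\Z$. Write $\Lambda=\Lambda_0\oplus\Z\tau$ with $a(\Lambda_0)=0$ and $a(\tau)=1$. Then $D\one_{a=t}$ is the divisor of a $\Lambda_0$-elliptic function $A$. Classes of level $\eta$ with divisor $D$ exist, and each has a representative with
\begin{equation}\label{eq:normal}
 \Delta=D\one_{a\le t},\qquad j_\lambda\in\C^\times\ \ (\lambda\in\Lambda_0),\qquad j_\tau\in\C^\times A .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
First consider a cocycle of $\Lambda$ alone, without zeros or poles. On $\Lambda_0$ it defines a line bundle on $\C/\Lambda_0$ that is invariant under translation by the non-torsion point $\tau$. This bundle has degree $0$. So after multiplying by a coboundary, $j_\lambda$ is constant for $\lambda\in\Lambda_0$. Then $j_\tau$ is entire and elliptic, hence constant. Thus the cocycle is equivalent to a character of $\Lambda$.

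(i) We may therefore assume that $\Delta=0$ and that $j|_\Lambda$ is a character. The relation
\begin{equation}\label{eq:semi}
 j_\eta(w+\lambda)j_\lambda(w)=j_{\eta\lambda}(\eta w)j_\eta(w)
\end{equation}
makes $j_\eta'/j_\eta$ periodic under $\Lambda$, so $j_\eta=ce^{\kappa w}$. The coboundary of $e^{\kappa w/(\eta-1)}$ removes the exponential and leaves a homomorphism. Its values have the stated form. They determine it, since the $h_z$ generate $\Pi(\Lambda,\eta)$.

(ii) The function $A$ exists by Abel's theorem. Setting $j_\lambda=1$ on $\Lambda_0$ and $j_\tau=A$ defines a cocycle of $\Lambda$ with $\Delta=D\one_{a\le t}$. Choose $j_\eta$ with divisor $\Delta-\Delta\circ\eta$. The quotient of the two sides of \eqref{eq:semi} is a cocycle of $\Lambda$ without zeros or poles. After adjusting $j_\eta$, it is a character. Multiplying $j|_\Lambda$ by a character $\psi$ changes this quotient by $\psi((\eta-1)\lambda)$, so we can make it trivial. Then $j$ extends to $\Pi(\Lambda,\eta)$. The last assertion follows from (i).
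\end{proof}

A form $a$ as in (ii) exists if $D$ is supported on a coset of a subgroup with two generators: take $a$ vanishing on lifts of the generators.

\subsection{Operations on classes}

Classes can be transported by multiplication by $\alpha\in F$ with $\rho(\alpha)>0$, which we call a \emph{homothety}, and by translation by points of $X[\eta-1]$. Divisors and values are transported with them.

The \emph{reflection} $j^*$ of $j$ is given by $j_h^*(w):=j_{h^*}(-w)^{-1}$, where $h^*(w):=-h(-w)$, and by $\Delta^*(z):=D(-z)-\Delta(-z)$. It has divisor $z\mapsto D(-z)$ and values
\begin{equation}\label{eq:reflect}
 u_{j^*}(z;\eta)=\eta^{D(-z)}u_j(-z;\eta)^{-1}.
\end{equation}

Finally, let $\Pi'\subset\Pi$ be two of our groups, and let $j$ be a class for $\Pi'$. Choose representatives $r$ for $\Pi'\backslash\Pi$. For $h\in\Pi$, write $rh=g_rr'$ with $g_r\in\Pi'$ and $r'$ a representative. The \emph{transfer} of $j$ consists of the functions $\prod_rj_{g_r}(r'w)$ together with $\sum_r\Delta\circ r$. It has divisor $\sum_rD\circ r$. This is corestriction in hypercohomology for the two-term complex $f\mapsto\operatorname{div}f$, so it is transitive and obeys the double coset formula.

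To evaluate a transfer at $z$, use representatives $r,rh_z,rh_z^2,\dots$ along each cycle of $h_z$ on $\Pi'\backslash\Pi$. The transfer from level $\eta^n$ to level $\eta$ then has value $u_j(z;\eta^n)$. The transfer from $\Lambda$ to $\Lambda'\supset\Lambda$ has value
\begin{equation}\label{eq:transfer}
 \prod_Ou_j(z_O;\eta^{|O|}),
\end{equation}
where $O$ runs over the $\eta$-orbits in the fibre of $X_\Lambda\to X_{\Lambda'}$ over $z$, and $z_O\in O$.

\subsection{The smoothed values}

A \emph{smoothing prime} is a prime $\fa$ of $F$ whose norm is a prime number larger than $3$. The divisor $D_\fa:=\one_{X[\fa]}-\N\fa\,[0]$ is balanced and $\eta_0$-invariant, and it is supported on a cyclic group. For $n\in\{2,3\}$, let $T_n$ be the transfer from $\Lambda$ to $n^{-1}\Lambda$ followed by the homothety $n$. These two operators commute and preserve $D_\fa$.

\begin{proposition}\label{prop:smoothed}
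There is a unique class $j_{\fa,\Lambda}$ of level $\eta_0$ with divisor $D_\fa$ that is fixed by $T_2$ and $T_3$. Write $u_\fa(z,\Lambda;\eta)$ for its values. Then:
\begin{enumerate}[(i)]
\item $u_\fa(\alpha z,\alpha\Lambda;\eta)=u_\fa(z,\Lambda;\eta)$ if $\rho(\alpha)>0$;
\item $u_\fa(-z,\Lambda;\eta)=u_\fa(z,\Lambda;\eta)^{-1}$ if $z\notin X[\fa]$;
\item $j_{\fa,\fc^{-1}\Lambda}$ is the transfer of $j_{\fa,\Lambda}$ for every integral ideal $\fc$ prime to $\fa$;
\item $u_\fa(z,\fa'^{-1}\Lambda;\eta)/u_\fa(z,\Lambda;\eta)^{\N\fa'}$ is symmetric in the smoothing primes $\fa$ and $\fa'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P:=\Hom(\Pi(\Lambda,\eta_0),\C^\times)$, written additively. The operator $T_n$ multiplies the restriction of a homomorphism to $\Lambda$ by $n^2$, and it acts as $n^3$ on the homomorphisms trivial on $\Lambda$. So $(T_n-n^2)(T_n-n^3)=0$ on $P$. The ideal $(T_2-1,T_3-1)$ of $\Z[T_2,T_3]\subset\operatorname{End}(P)$ thus contains $21$ and $208$. Hence we can write $1=A_2(T_2-1)+A_3(T_3-1)$ in this ring, and $P$ has no nonzero fixed element.

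If $j$ is any class with divisor $D_\fa$, then $c_n:=(T_n-1)j$ lies in $P$ and $(T_3-1)c_2=(T_2-1)c_3$. So $j-A_2c_2-A_3c_3$ is fixed.

Homotheties, reflection and transfers commute with $T_2$ and $T_3$. So does restriction from $\fa'^{-1}\Lambda$ to $\Lambda$, as the index is prime to $6$. Each of (i)--(iv) therefore compares two fixed classes with the same divisor, and such classes coincide.
\end{proof}

Let $\ff\ne\cO_F$ be an integral ideal whose narrow ray class field $F(\ff)$ is totally imaginary. Let $\eta_\ff$ be the least level congruent to $1$ modulo $\ff$. For $\fa\nmid\ff$ and integral $\fb$ prime to $\ff$, put
\[
 u_{\fa,\ff}(\fb):=u_\fa(1,\ff\fb^{-1};\eta_\ff).
\]
By (i), this depends only on the narrow ray class of $\fb$. Let $\zeta_\ff(\fb,s)$ be the partial zeta function of that class.

\begin{proposition}\label{prop:limit}
If $\fa$ is prime to $6\N\ff$, then
\[
 \log|u_{\fa,\ff}(\fb)|^2=\zeta_\ff'(\fa\fb,0)-\N\fa\,\zeta_\ff'(\fb,0).
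\]
\end{proposition}

\begin{proof}
Put $\Lambda:=\ff\fb^{-1}$, $\eta:=\eta_\ff$ and $N:=\N\fa$. We recall the construction of \cite[Sections~2.1--2.2]{BCG}, where the unit is our $\eta^{-1}$ and the linear form is our $-a$ (for the sign, see \cite[Section~5.2]{Zhang}). It provides $z_0\in1+\Lambda$, a positive form $a$ with $a(\Lambda)=\Z$ and $a(z_0)=a(\eta z_0)=0$, and a generator $\gamma$ of $\Lambda\cap\Q z_0$ with $\fa^{-1}\Lambda=\Lambda+\Z\gamma/N$. With $\delta$ running over $\Lambda/\Z\gamma$, let
\[
 \Gamma_m(w):=\frac{\prod_{a(\delta)<0\le a(\eta\delta)}\bigl(1-e^{2\pi im(w-\delta)/\gamma}\bigr)}
 {\prod_{a(\eta\delta)<0\le a(\delta)}\bigl(1-e^{2\pi im(\delta-w)/\gamma}\bigr)},
 \qquad \Phi:=\Gamma_N/\Gamma_1^N .
\]
By \cite[Theorem~3.2]{BCG}, the right side of the proposition is $\log|\Phi(z_0)|^2$. By \cite[Section~2.2, Remark~(3)]{BCG}, we have $|\Phi(z_0)\Phi(-z_0)|=1$.

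Represent $j_{\fa,\Lambda}$ as in \eqref{eq:normal} with $t=-1$. Using the coboundary of an exponential, arrange that $|j_\lambda|=1$ for $\lambda\in\Lambda_0$. Both $j_\eta$ and $\Phi$ have divisor $\Delta-\Delta\circ\eta$.

Let $\lambda\in\Lambda_0$. By \eqref{eq:semi}, $j_\eta(w+\lambda)/j_\eta(w)$ is elliptic for $\eta^{-1}\Lambda_0=\gamma(\Z+\Z\omega)$, where $\operatorname{Im}\omega>0$. The same holds for $\Phi(w+\lambda)/\Phi(w)$. Indeed, this is a finite product of factors $(\theta_0(Nx,N\omega)/\theta_0(x,\omega)^N)^{\pm1}$ with $x=(\delta-w)/\gamma$, where
\[
 \theta_0(x,\omega):=\prod_{n\ge0}(1-e^{2\pi i(n\omega+x)})(1-e^{2\pi i((n+1)\omega-x)}),
\]
and these factors are elliptic because $N$ is odd.

So translation by $\lambda$ multiplies the nowhere vanishing entire function $j_\eta/\Phi$ by a constant. Hence $j_\eta=ce^{\kappa w}\Phi$. Taking $\lambda=\gamma$ in \eqref{eq:semi} gives $|e^{\kappa\gamma}|=1$. Since $z_0\in\Q\gamma$ and $(1-\eta)z_0\in\Lambda_0$, we get $|u_\fa(\pm1,\Lambda;\eta)|=|c\,\Phi(\pm z_0)|$. Proposition~\ref{prop:smoothed}(ii) now forces $|c|=1$.
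\end{proof}

\section{A convolution identity}\label{sec:identity}

In this section $j$ is a class of level $\eta$ with divisor
\[
 D=[x_1]+[x_2]-[y_1]-[y_2],\qquad x_1+x_2=y_1+y_2 .
\]
We write $u:=u_j$ and $G:=X[\eta-1]$. We assume:
\begin{equation}\label{eq:rank}
\parbox{0.8\textwidth}{for each $s\in G$, the subgroup $\langle y_1-x_1,\ x_2-x_1,\ s-2x_1\rangle$ of $X$ can be generated by two elements.}
\end{equation}
We compute the convolution of $u(\,\cdot\,;\eta)$ with itself, and then draw a consequence modulo primes dividing $\eta-1$.

\subsection{The identity}

\begin{theorem}\label{thm:identity}
Let $s\in G$, and suppose that $E(z):=D(z)-D(s-z)$ is not identically zero. Then there are $e_z\in\eta^\Z$ and $e_z'\in\pm\eta^\Z$ with
\[
 \frac1{\eta-1}\sum_{z\in G}e_z\,u(z;\eta)u(s-z;\eta)
 +\frac1{\eta+1}\sum_{\substack{z\in X\\(\eta+1)z=s}}e_z'\,u(z;\eta^2)=0 .
\]
\end{theorem}

\begin{proof}
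\emph{Step 1. A symmetric cocycle.}
By \eqref{eq:rank}, we can lift $x_i,y_i,s$ to $F$ and choose a positive form $a$ with $a(\Lambda)=\Z$, so that $x_1+x_2=y_1+y_2$ and $a(x_i)=a(y_i)=a(s/2)$. Let $\Lambda_0$ and $\tau$ be as in Lemma~\ref{lem:exist}, and represent $j$ as in \eqref{eq:normal}.

We may still change $s$ by an element of $\Lambda_0$. Do this so that none of $x_1,x_2,y_1,y_2$ lies in $s/2+\Lambda_0$. This is possible: otherwise these points would represent the four classes of $(s/2+\frac12\Lambda_0)/\Lambda_0$, and $E$ would vanish.

Now move the origin to $s/2$. Then $E(z)=D(z)-D(-z)$ is odd and supported on $a^{-1}(\Z)$, and $\Delta=D\one_{a\le0}$. Let $\Pi$ be the group $\Pi(\Lambda,\eta)$ in the new coordinate, and let $\Pi_1$ be the set of its elements of slope $\eta$. Since $s\in G$, the involution $\iota(w):=\tau-w$ normalizes $\Pi$, and $E$ is $\Pi$-invariant. The functions
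\[
 J_h(w):=j_h(w)\,j_{\iota h\iota}(\iota w)\qquad(h\in\Pi)
\]
form a cocycle. We have $J_\lambda=1$ for $\lambda\in\Lambda_0$, and $J_\tau=R$ with $R(w):=A(w)/A(-w)$. Moreover,
\begin{equation}\label{eq:ordJ}
 \ord_zJ_h=E(z)\bigl(\one_{a(z)\le0}-\one_{a(hz)\le0}\bigr).
\end{equation}

\emph{Step 2. An identity of elliptic functions.}
Let $\sigma,\zeta,\wp$ be the Weierstrass functions of $\Lambda_0$. The elliptic function
\[
 B(w):=\sigma(w-x_1)\sigma(w-x_2)\sigma(w+y_1)\sigma(w+y_2)/\sigma(w)^4
\]
has a pole of order exactly $4$ at $0$, and $R(w)=B(w)/B(-w)$. Since $E\ne0$, it is not even. So $B$ is proportional to $Q(\wp)+\wp'$ for a polynomial $Q$ of degree exactly $2$. Put
\[
 \xi:=\zeta+\frac{Q'(\wp)\,\wp'}{4(Q(\wp)+\wp')}=\zeta+\frac{Q'(\wp)}8\Bigl(1-\frac1R\Bigr).
\]
The poles of the two summands at $\Lambda_0$ cancel. So $\xi$ has poles only at points $z$ with $a(z)=0$ and $E(z)>0$, of order at most $E(z)$. The function
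\[
 \Omega(w,w'):=\zeta(w'-w)+\xi(w)+\xi(-w')
\]
is elliptic in each variable. We claim that
\begin{equation}\label{eq:corner}
 \sum_{m,n\in\{0,1\}}(-1)^{m+n}R(w)^{-m}R(w')^n\,\Omega\bigl((-1)^mw,(-1)^nw'\bigr)=0 .
\end{equation}
Let $(x,y)$ and $(x',y')$ be the values of $(\wp,\wp')$ at $w$ and $w'$. The addition formula for $\zeta$ gives
\[
 \Omega(w,w')=\frac{y+y'}{2(x'-x)}+\frac{Q'(x)y}{4(Q(x)+y)}-\frac{Q'(x')y'}{4(Q(x')-y')} .
\]
The claim says that the part of $(Q(x)+y)(Q(x')-y')\Omega$ that is odd in both $y$ and $y'$ vanishes. That part is
\[
 yy'\left(\frac{Q(x')-Q(x)}{2(x'-x)}-\frac{Q'(x)+Q'(x')}4\right),
\]
which is zero because $Q$ is quadratic.

\emph{Step 3. Contours.}
Let $\gamma$ generate $\Lambda_0\cap\eta^{-1}\Lambda_0$. The real linear forms $\operatorname{Im}(z/\gamma)$ and $\rho(\eta)a(z)-a(\eta z)$ on $F\otimes\R$ both vanish at $\gamma$ and at $(1,0)$. So they are proportional, and we choose the sign of $\gamma$ to make the ratio positive.

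For $h\in\Pi_1$, the function $J_h$ is $\gamma$-periodic, and the equation $\rho(\eta)a(z)=a(hz)$ defines a horizontal circle in the cylinder $\C/\Z\gamma$. As $\rho(\eta)$ is irrational, a point $z\in F$ lies on this circle only if $a(z)=a(hz)=0$. Let $C_h$ be the circle, oriented by $\gamma$ and slightly indented around the poles of the functions integrated below. We indent so that points with $E(z)>0$ lie above $C_h$ and the other points lie below it. The set $\Lambda_0\backslash\Pi_1/\Lambda_0$ is finite. We choose the indentations for representatives of it and transport them by translation.

Multiply \eqref{eq:corner} by $J_h(w)$, put $w'=hw$, integrate over $C_h$, and sum over the double cosets. For the element $h_1(w):=h(w-m\tau)+n\tau$ of $\Pi_1$, the cocycle relation gives
\[
 J_{h_1}(w+m\tau)=R(w)^{-m}R(hw)^nJ_h(w).
\]
The map $h\mapsto h_1$ permutes the double cosets. Reindexing therefore yields
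\begin{equation}\label{eq:sum}
 \sum_{h\in\Lambda_0\backslash\Pi_1/\Lambda_0}\ \sum_{m,n\in\{0,1\}}(-1)^{m+n}
 \int_{C_h^{mn}}J_h(w)\,\Omega(\iota^mw,\iota^nhw)\,dw=0,
\end{equation}
where $C_{h_1}^{mn}:=C_h+m\tau$. The height of $z$ over $C_h^{mn}$ is a positive multiple of $\rho(\eta)(a(z)-m)-(a(hz)-n)$. With our rule for indentations, it follows that
\begin{equation}\label{eq:sides}
\begin{aligned}
 &z\text{ is above }C_h^{mn}&&\text{if }E(z)>0,\ a(z)\ge m,\ a(hz)\le n;\\
 &z\text{ is below }C_h^{mn}&&\text{if }E(z)<0,\ a(z)\le m,\ a(hz)\ge n.
\end{aligned}
\end{equation}

\emph{Step 4. Cancellation.}
Fix $h$ and expand $\Omega$ in \eqref{eq:sum}. Each of the twelve terms is $\zeta$ or $\xi$ evaluated at some $\mu w+\nu$ with $\mu\gamma\in\Lambda_0$. Subtract from each term the multiple of $w$ that makes it $\gamma$-periodic. This multiple is additive in $\mu$ and independent of $\nu$, so $\Omega$ is unchanged. We keep the same notation for the modified terms.

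The terms now pair off. The contribution of $h$ is the sum of the integrals of $J_h$ times the kernels in the first column below, over the cycles in the second.
\[
\begin{array}{l|c|l}
\text{kernel}&\text{cycle}&\text{possible poles other than those of }J_h\\ \hline
\xi(w)&C_h^{00}-C_h^{01}&E(z)>0,\ a(z)=0,\ a(hz)\le0\\
\xi(\tau-w)&C_h^{11}-C_h^{10}&E(z)<0,\ a(z)=1,\ a(hz)\ge1\\
\xi(-hw)&C_h^{00}-C_h^{10}&E(z)<0,\ a(z)\le0,\ a(hz)=0\\
\xi(hw-\tau)&C_h^{11}-C_h^{01}&E(z)>0,\ a(z)\ge1,\ a(hz)=1\\
\zeta(hw-w)&C_h^{00}-C_h^{11}&hz-z\in\Lambda_0\\
\zeta(hw-\iota w)&C_h^{01}-C_h^{10}&hz-\iota z\in\Lambda_0
\end{array}
\]
In the first four rows, the remaining poles of the kernel are cancelled by zeros of $J_h$, by \eqref{eq:ordJ}. A pole of $J_h$ has either $E(z)>0$, $a(z)\ge1$, $a(hz)\le0$, or $E(z)<0$, $a(z)\le0$, $a(hz)\ge1$. By \eqref{eq:sides}, it lies above all four contours or below all four. Again by \eqref{eq:sides}, the first four cycles enclose no pole of their integrands. These rows contribute $0$.

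\emph{Step 5. Residues.}
In the fifth row, $C_h^{11}$ lies above $C_h^{00}$ because $\rho(\eta)>1$. A pole $z$ has $a(hz)=a(z)$, so $J_h$ has order $0$ there and the residue is $J_h(z)/(\eta-1)$. The pole is enclosed if $0<a(z)<1$, and it is not enclosed if $a(z)\notin[0,1]$. A pole $z$ with $a(z)=0$ corresponds to the pole $z+\tau$ for $h_1(w)=h(w-\tau)+\tau$. Exactly one of these two is enclosed, since $C_{h_1}^{11}=C_h^{00}+\tau$.

So, as $h$ runs over the double cosets, each fixed point of $\Pi_1$ on $F/\Lambda$ occurs exactly once. After multiplying $h$ on the left by an element of $\Lambda_0$, we may assume $hz=z$. Then $J_h(z)$ is, up to a power of $\eta$, the product of the values of $j$ at $z$ and at $\iota z$.

In the last row, $C_h^{10}$ lies above $C_h^{01}$. The same count shows that each solution of $hz=\iota z$ in $F/\Lambda$ occurs exactly once. At such a point $E(z)=E(\iota z)=-E(z)$, so $E(z)=0$ and the residue is $J_h(z)/(\eta+1)$. We may assume that $hz=\iota z$ in $F$. The element $\iota h\iota h$ has slope $\eta^2$ and fixes $z$, and
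\[
 J_h(w)/j_{\iota h\iota h}(w)=j_{\iota h\iota}(\iota w)/j_{\iota h\iota}(hw)
\]
tends to a power of $-\eta$ as $w\to z$. So $J_h(z)\in\pm\eta^\Z u(z;\eta^2)$.

In the original coordinate, the two sets of points are $G$ and $\{z:(\eta+1)z=s\}$. Thus \eqref{eq:sum} is $2\pi i$ times the asserted identity.
\end{proof}

\subsection{Reduction modulo a prime}

Let $\|\cdot\|$ be a non-archimedean absolute value on $\C$ of odd residue characteristic $p$. Its residue field $\kappa$ is algebraically closed.

\begin{proposition}\label{prop:poly}
Suppose that $\|\eta-1\|<1$, that the $p$-part of $G$ is cyclic, and that $\|u(z;\eta^2)\|\le1$ on $X[\eta^2-1]$. Let $z\in G$, and let $t\in G$ have order $p$. Then the reduction of $u(z+it;\eta)$ is a polynomial function of $i\in\mathbb F_p$ of degree at most $(p-1)/2$.
\end{proposition}

\begin{proof}
The hypothesis gives $\|u(z;\eta)\|\le1$ on $G$. Let $\bar u\in\kappa[G]$ be the reduction. We claim that $\bar u^2=0$ in this group ring.

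If $E\ne0$ for a given $s$, then the coefficient of $s$ in $\bar u^2$ vanishes by Theorem~\ref{thm:identity}, since $\|\eta+1\|=1$. If $E=0$, then $j$ and the translate of $j^*$ by $s$ have the same divisor. By \eqref{eq:reflect} and Lemma~\ref{lem:exist}(i), $\bar u(z)\bar u(s-z)$ is then a constant times a character of $G$. Its sum over $G$ vanishes because $p$ divides $|G|$.

Let $p^n$ be the order of the $p$-part of $G$. The ring $\kappa[G]$ is a product of copies of $\kappa[T]/(T-1)^{p^n}$, with $[t]-1=(T-1)^{p^{n-1}}$. In each factor, $\bar u$ is divisible by $(T-1)^{(p^n+1)/2}$. Hence $([t]-1)^{(p+1)/2}\bar u=0$, which is the assertion.
\end{proof}

\section{The integral rank-$1$ Stark conjecture over the cubic resolvent}\label{sec:cubic}

We prove Theorem~\ref{thm:C}. We first show that the values are units at a large supply of primes, for every extension of those primes to $\C$. We then establish a Frobenius congruence at these primes, and deduce the reciprocity law.

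\subsection{Auxiliary primes}

Let $\ell$ be an odd prime unramified in $F$. Call a prime $\fp$ of $F$ \emph{$\ell$-admissible} if
\begin{itemize}
\item $p:=\N\fp$ is an odd prime, and $p\cO_F=\fp\fp'$ with $\fp'$ prime of degree $2$;
\item $\ell\nmid p-1$; and
\item $\ell$ divides the order of $\eta_0$ modulo $\fp'$.
\end{itemize}
In that case, for $\ell\nmid m$, the $p$-part of $X[\eta_0^m-1]\cong\cO_F/(\eta_0^m-1)$ is cyclic and $\fp$-primary. Let $\widetilde F$ be the Galois closure of $F$.

\begin{lemma}\label{lem:primes}
\begin{enumerate}[(i)]
\item Let $H\supset\widetilde F$ be a finite Galois extension of $\Q$, and let $\sigma\in\Gal(H/F)$ be nontrivial on $\widetilde F$. For every large $\ell$, there are infinitely many primes $\fP$ of $H$ with Frobenius $\sigma$ over $\Q$ such that $\fP\cap F$ is $\ell$-admissible.
\item Given a level $\eta$ and the prime $\ell$, there are an integer $m\ge1$ prime to $\ell$, an odd prime $q$ split completely in $F$, and a prime $\fq\mid q$, such that $\eta^m\equiv-1\pmod\fq$ and $\eta^{2m}\not\equiv1$ modulo the other primes above $q$.
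\end{enumerate}
\end{lemma}

\begin{proof}
The three conjugates of a level have product $1$. They span the irreducible $2$-dimensional representation of $S_3$ in $\widetilde F^\times\otimes\Q$, so any two are multiplicatively independent.

(i) Let $\theta_2,\theta_3$ be $\ell$-th roots of the two conjugates of $\eta_0$ that $\sigma$ interchanges. For large $\ell$, we have $H\cap\Q(\mu_\ell)=\Q$ and $[H(\mu_\ell,\theta_2,\theta_3):H(\mu_\ell)]=\ell^2$. So, for a generator $\zeta$ of $\mu_\ell$, we can extend $\sigma$ by $\zeta\mapsto\zeta^{-1}$, $\theta_2\mapsto\theta_3$, $\theta_3\mapsto\zeta\theta_2$. At a prime with this Frobenius, $p\equiv-1\pmod\ell$ and $\theta_2^{p^2-1}\equiv\zeta$. So $\eta_0$ is not an $\ell$-th power modulo $\fp'$. Now apply Chebotarev's theorem.

(ii) Let $\theta_1,\theta_2$ be $2^n$-th roots of $\eta$ and of another conjugate. By Kummer theory, the Galois group of $\widetilde F(\mu_{2^n},\theta_1,\theta_2)/\widetilde F(\mu_{2^n})$ has bounded index in $\mu_{2^n}^2$. So for large $n$ it contains $(-1,\sqrt{-1})$. The field $\widetilde F(\mu_{2^n},\theta_1,\theta_2)$ is unramified at $\ell$, so there is an odd prime $q\not\equiv1\pmod\ell$ with this Frobenius. For $m:=(q-1)/2^n$, the three conjugates of $\eta^m$ reduce to $-1,\sqrt{-1},\sqrt{-1}$.
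\end{proof}

\subsection{Valuations}

Fix an $\ell$-admissible prime $\fp$ and any absolute value $\|\cdot\|$ on $\C$ extending the $\fp$-adic absolute value of $F$. For a class $j$ and $z\in X$, put
\[
 f_j(z):=\tfrac1m\log\|u_j(z;\eta_0^m)\|,
\]
for any $m$ for which the right side is defined. This is independent of $m$. We write $*$ for convolution on $X$.

\begin{lemma}\label{lem:phi}
There is a unique function $\varphi=\varphi_\Lambda\colon X\to\R$ with $\varphi(0)=0$ such that $f_j-D*\varphi$ is constant for every class $j$ with balanced divisor $D$. It satisfies $\varphi_{\alpha\Lambda}(\alpha z)=\varphi_\Lambda(z)$ for $\rho(\alpha)>0$. For $\Lambda\subset\Lambda'$, it satisfies
\begin{equation}\label{eq:phidist}
 \varphi_{\Lambda'}(z)=\sum_{t\in\Lambda'/\Lambda}\varphi_\Lambda(z+t)+\mathrm{const}.
\end{equation}
\end{lemma}

\begin{proof}
The balanced divisors form the square of the augmentation ideal of $\Z[X]$. So they are generated by translates of divisors $[x+y]+[0]-[x]-[y]$. By Lemma~\ref{lem:exist}, each balanced $D$ is the divisor of a class $j$ of some level, and $f_D:=f_j$ is well defined modulo constants. The map $D\mapsto f_D$ is $\Z[X]$-linear.

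For a finite subgroup $B\subset X$, the divisor $D_B:=2|B|[0]-2\cdot\one_B$ is balanced, and $D*D_B=2|B|D$ for every balanced $D$ supported on $B$. So $f_{D_B}/(2|B|)$ has the required property on $B$, for such $D$. It is the only such function on $B$ up to constants, because $D_B*\psi=2|B|\psi+\mathrm{const}$ on $B$. Normalized to vanish at $0$, these functions glue. The last two assertions follow from uniqueness and \eqref{eq:transfer}.
\end{proof}

\begin{proposition}\label{prop:phi}
If $\ell\nmid m$, then $\varphi_\Lambda=0$ on $X_\Lambda[\eta_0^m-1]$ for every $\Lambda$.
\end{proposition}

\begin{proof}
We may replace $m$ by a multiple prime to $\ell$. By Lemma~\ref{lem:primes}(ii), we may then assume that $\eta:=\eta_0^m$ satisfies $\eta\equiv1\pmod\fp$ and $\eta\equiv-1\pmod\fq$, and that the $q$-part of $X[\eta^2-1]$ is cyclic. Put
\[
 r_x(z):=\varphi_\Lambda(z+x)-\varphi_\Lambda(z)\qquad(x\in X[\fq],\ z\in X[\eta^2-1]).
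\]
There are finitely many $\Lambda$ up to homothety. So $r_x(z)$ has a maximum $\mu\ge0$ over all $\Lambda,x,z$. Since $r_{-x}(z+x)=-r_x(z)$, the minimum is $-\mu$.

Suppose that $r_x(b)=\mu$. We claim that $r_x=\mu$ at $(p+1)/2$ or more points of $b+X[\fp]$. The divisor
\[
 D:=[-b-x]+[-\eta b+x]-[-b]-[-\eta b]
\]
is balanced. It is $\eta$-invariant because $\eta x=-x$ and $\eta^2b=b$. The subgroup in \eqref{eq:rank} is $\langle x,(1-\eta)b,s+2b\rangle$. Its $q$-part is cyclic and its prime-to-$q$ part has two generators, so \eqref{eq:rank} holds.

By Lemma~\ref{lem:exist}, there is a class $j$ of level $\eta$ with divisor $D$ and $u_j(0;\eta)=1$. We have
\[
 (D*\varphi)(z)=r_x(z+b)+r_{-x}(z+\eta b).
\]
On $X[\eta^2-1]$ this is at most $2\mu$. On $X[\eta-1]$ it equals $2r_x(z+b)$, because $\varphi$ is $\eta$-invariant. Hence $f_j=D*\varphi-2\mu$ is at most $0$ on $X[\eta^2-1]$, and Proposition~\ref{prop:poly} applies. So the reduction of $u_j(\,\cdot\,;\eta)$ on $X[\fp]$ is a nonzero polynomial of degree at most $(p-1)/2$. It is nonzero at $(p+1)/2$ or more points $t$, and there $r_x(b+t)=\mu$. This proves the claim.

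Now assume that $\mu>0$. If $r_x$ took the value $-\mu$ on $b+X[\fp]$, then the claim for $r_{-x}$ would give $(p+1)/2$ such points. This is impossible in a set of $p$ elements. So \eqref{eq:phidist} gives
\[
 \varphi_{\fp^{-1}\Lambda}(b+x)-\varphi_{\fp^{-1}\Lambda}(b)=\sum_{t\in X[\fp]}r_x(b+t)>\frac{p+1}2\mu-\frac{p-1}2\mu=\mu,
\]
contradicting maximality. Therefore $\mu=0$.

Equation \eqref{eq:phidist} now reads $\varphi_{\fq^{-1}\Lambda}(z)=q\,\varphi_\Lambda(z)$ on $X[\eta^2-1]$. So the maximum of $|\varphi_\Lambda(z)|$ over all $\Lambda$ and all $z\in X[\eta^2-1]$ is $0$.
\end{proof}

\subsection{The reciprocity law}

Let $\ff$ and $\fa\nmid\ff$ be as in Section~\ref{sec:cocycles}, and write $\eta_\ff=\eta_0^{m_\ff}$. Congruences are taken modulo the maximal ideal of $\|\cdot\|$.

\begin{proposition}\label{prop:frob}
Suppose that $\ell\nmid m_\ff(\N\fa-1)$ and $\fp\nmid\fa\ff$. Then $\|u_{\fa,\ff}(\fb)\|=1$ and $u_{\fa,\ff}(\fb\fp)\equiv u_{\fa,\ff}(\fb)^p$.
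\end{proposition}

\begin{proof}
Put $\Lambda:=\ff\fb^{-1}$, and note that $X[\fa]\subset X[\eta_0^{\N\fa-1}-1]$. By Proposition~\ref{prop:phi}, $\|u_\fa(z,\Lambda;\eta_\ff)\|$ is independent of $z$. By Proposition~\ref{prop:smoothed}(ii), it equals $1$.

Let $d$ be the order of $\eta_\ff$ modulo $\fp$, and put $\eta:=\eta_\ff^d$. We show that
\begin{equation}\label{eq:cong}
 u_\fa(1+t,\Lambda;\eta)\equiv u_\fa(1,\Lambda;\eta)\qquad(t\in X[\fp]).
\end{equation}
The divisor $D_\fa$ is the sum of the divisors $D_x:=[x]+[-x]-2[0]$ over the pairs $\{\pm x\}$ of nonzero points of $X[\fa]$. Choose one pair in each $\eta$-orbit. Let $n_x\mid\N\fa-1$ be the length of its orbit, and let $j_x$ be a class of level $\eta^{n_x}$ with divisor $D_x$ and value $1$ at $0$. The product of the transfers of the $j_x$ to level $\eta$ has divisor $D_\fa$. By Lemma~\ref{lem:exist}(i),
\[
 u_\fa(z,\Lambda;\eta)=c\,\psi(z)\prod_xu_{j_x}(z;\eta^{n_x})\qquad(z\in X[\eta-1])
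\]
for a constant $c$ and a character $\psi$. Here $\psi(t)\equiv1$, as $\psi(t)^p=1$.

By Proposition~\ref{prop:phi}, $f_{j_x}$ vanishes on $X[\eta^{2n_x}-1]$. Condition \eqref{eq:rank} holds for $\pm D_x$, the subgroup being contained in $\langle x,s\rangle$. So Proposition~\ref{prop:poly} applies to both $j_x$ and $j_x^{-1}$. On $1+X[\fp]$ we obtain two polynomials of degree at most $(p-1)/2$ whose product is $1$ at all $p$ points. Both must be constant, and \eqref{eq:cong} follows.

The $\eta_\ff$-orbits on $1+X[\fp]$ are $\{1\}$ and $(p-1)/d$ orbits of length $d$. By Proposition~\ref{prop:smoothed}(iii), \eqref{eq:transfer} and \eqref{eq:cong},
\[
 u_{\fa,\ff}(\fb\fp)\equiv u_{\fa,\ff}(\fb)\,\bigl(u_{\fa,\ff}(\fb)^d\bigr)^{(p-1)/d}=u_{\fa,\ff}(\fb)^p.\qedhere
\]
\end{proof}

Write $\sigma_\fc$ for the Artin symbol of $\fc$.

\begin{theorem}\label{thm:recip}
The numbers $u_{\fa,\ff}(\fb)$ are units of $F(\ff)$, and $u_{\fa,\ff}(\fb)^{\sigma_\fc}=u_{\fa,\ff}(\fb\fc)$. They have absolute value $1$ above the real place of $F$.
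\end{theorem}

\begin{proof}
\emph{Step 1. Algebraicity.} By Lemma~\ref{lem:primes}(i), some pair $(\ell,\fp)$ satisfies the hypotheses of Proposition~\ref{prop:frob}. If $u_{\fa,\ff}(\fb)$ were transcendental, we could extend the $\fp$-adic absolute value to $F(u_{\fa,\ff}(\fb))$, and then to $\C$, with $\|u_{\fa,\ff}(\fb)\|\ne1$. This contradicts the proposition.

\emph{Step 2. Reciprocity.} Let $H/\Q$ be a finite Galois extension containing $F(\ff)$ and the finitely many numbers $u_{\fa,\ff}(\fb)$. Let $\sigma\in\Gal(H/F)$ be nontrivial on $\widetilde F$, with restriction $\sigma_\fc$ to $F(\ff)$. For infinitely many primes $\fP$, Lemma~\ref{lem:primes}(i) and Proposition~\ref{prop:frob} give
\[
 \sigma(u_{\fa,\ff}(\fb))\equiv u_{\fa,\ff}(\fb)^p\equiv u_{\fa,\ff}(\fb\fc)\pmod\fP .
\]
So the outer terms are equal. These elements $\sigma$ form the complement of a subgroup of index $2$, so they generate $\Gal(H/F)$. This proves the reciprocity law, and it shows that $u:=u_{\fa,\ff}(\cO_F)$ lies in $F(\ff)$.

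\emph{Step 3. The real place.} Complex conjugation $c\in\Gal(F(\ff)/F)$ at the real place is the Artin symbol of $(\alpha)$, where $\alpha\equiv-1\pmod\ff$ and $\rho(\alpha)>0$. By Proposition~\ref{prop:smoothed}(i) and (ii), $u^c=u_\fa(-1,\ff;\eta_\ff)=u^{-1}$. So $u$ has absolute value $1$ above that place.

\emph{Step 4. Units.} Let $\fl\nmid\fa\ff$ be a prime. Apply Proposition~\ref{prop:smoothed}(iii) and \eqref{eq:transfer} to $\ff\fl\subset\ff$ at $z=1$. Represent the fibre by elements $\beta\equiv1\pmod\ff$ with $\rho(\beta)>0$. The class with $\beta\in\fl$ contributes $u_{\fa,\ff}(\beta\fl^{-1})=u^{\sigma_\fl^{-1}}$. The other orbits correspond to the elements of $\Gal(F(\ff\fl)/F(\ff))\cong(\cO_F/\fl)^\times/\langle\eta_\ff\rangle$, and they contribute the numbers $u_{\fa,\ff\fl}((\beta))$. By Step~2 for $\ff\fl$,
\begin{equation}\label{eq:norm}
 u^{1-\sigma_\fl^{-1}}=\N_{F(\ff\fl)/F(\ff)}\bigl(u_{\fa,\ff\fl}(\cO_F)\bigr).
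\end{equation}

Let $\fr$ be any prime of $F$, let $\pi$ generate a positive power of $\fr$, and let $\ell$ be a large prime. The field $F(\mu_\ell,\eta_0^{1/\ell},\pi^{1/\ell})$ has degree $\ell^2(\ell-1)$ over $F$ and is linearly disjoint from $F(\ff)$. So we can choose $\fl\ne\fr$ with $\sigma_\fl=c$ and $\N\fl\equiv1\pmod\ell$, such that $\eta_0$ is an $\ell$-th power modulo $\fl$ and $\pi$ is not.

Then $\ell$ divides the order of $\fr$ in the ray class group modulo $\fl$. As $\ell\nmid[F(\ff):F]$, all residue degrees of $F(\ff\fl)/F(\ff)$ above $\fr$ are divisible by $\ell$. By \eqref{eq:norm}, so are the valuations of $u^{1-c}=u^2$ above $\fr$. Since $\ell$ is arbitrarily large, these valuations vanish.
\end{proof}

\subsection{Construction of a Stark unit}

We use a standard criterion for condition (3); compare \cite[IV.1.2]{Tate}.

\begin{lemma}\label{lem:abelian}
Let $K/k$ be abelian, $W:=W_K$, and $\epsilon\in K^\times$. Suppose that for each $\sigma\in\Gal(K/k)$ we are given $\alpha_\sigma\in K^\times$ and $n_\sigma\in\Z$ such that $\sigma-n_\sigma$ kills $\mu(K)$ and
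\[
 \epsilon^{\sigma-n_\sigma}=\alpha_\sigma^W,\qquad \alpha_\sigma^{\sigma'-n_{\sigma'}}=\alpha_{\sigma'}^{\sigma-n_\sigma}
\]
for all $\sigma,\sigma'$. Then $K(\epsilon^{1/W})/k$ is abelian.
\end{lemma}

\begin{proof}
Let $y^W=\epsilon$. An extension of $\sigma$ sends $y$ to $\zeta y^{n_\sigma}\alpha_\sigma$ with $\zeta\in\mu(K)$, so $K(y)/k$ is Galois. Its composite with an extension of $\sigma'$ sends $y$ to
\[
 \zeta^{n_{\sigma'}}\zeta'^{\,n_\sigma}\,y^{n_\sigma n_{\sigma'}}\,\alpha_\sigma^{n_{\sigma'}}\alpha_{\sigma'}^{n_\sigma}\,\alpha_{\sigma'}^{\sigma-n_\sigma}.
\]
This is symmetric in the two extensions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
If the real place splits in $H$, take $\epsilon=1$. Otherwise choose $\ff$, divisible by exactly the finite places of $S$, with $H\subset F(\ff)$. Since the conjecture passes to subfields, we may assume that $H=F(\ff)$ and that $w$ is given by $H\subset\C$. Put $W:=W_H$.

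For smoothing primes $\fa$ prime to $6\N\ff$, put $u_\fa:=u_{\fa,\ff}(\cO_F)$. Theorem~\ref{thm:recip} and Proposition~\ref{prop:smoothed}(iv) give
\begin{equation}\label{eq:two}
 u_\fa^{\sigma_{\fa'}-\N\fa'}=u_{\fa'}^{\sigma_\fa-\N\fa}.
\end{equation}
These primes have density $1$. By Chebotarev's theorem (see \cite[IV.1.1]{Tate}), their Artin symbols exhaust $\Gal(H/F)$, and $W$ is the greatest common divisor of the numbers $\N\fa-1$ with $\sigma_\fa=1$. Write $W=\sum_ic_i(\N\fa_i-1)$ with $\sigma_{\fa_i}=1$, and put $\epsilon:=\prod_iu_{\fa_i}^{c_i}$.

By Proposition~\ref{prop:limit} and Theorem~\ref{thm:recip}, $\log|\epsilon^{\sigma_\fb}|_w=-W\zeta_\ff'(\fb,0)$ for all $\fb$. This is (1), and (2) is part of Theorem~\ref{thm:recip}. By \eqref{eq:two}, $\epsilon^{\sigma_\fa-\N\fa}=u_\fa^{-W}$. So Lemma~\ref{lem:abelian} applies with $\alpha_{\sigma_\fa}=u_\fa^{-1}$ and $n_{\sigma_\fa}=\N\fa$, and gives (3).
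\end{proof}

\section{The integral rank-$1$ Stark conjecture over quartic fields}\label{sec:quartic}

We prove Theorems~\ref{thm:B} and~\ref{thm:A}. The $L$-function over $k$ is the product of an abelian $L$-function over a totally real subfield and a complementary factor. A Stickelberger element accounts for the first factor, and a unit coming from the resolvent accounts for the second.

\subsection{Stickelberger elements}

The two lemmas below isolate the argument of \cite[Section~3.1]{Zhang} in a form that does not depend on the degree.

\begin{lemma}\label{lem:root}
Let $H/F$ be an abelian extension of number fields, let $\epsilon_F\in H^\times$ be such that $H(\epsilon_F^{1/W_H})/F$ is abelian, and let $\varsigma\in\Gal(H/F)$ fix $\mu(H)$. Then $\epsilon_F^{1-\varsigma}=\nu^{W_H}$ for some $\nu\in H^\times$.
\end{lemma}

\begin{proof}
Let $y^{W_H}=\epsilon_F$, and lift $\varsigma$ to $H(y)$. Each element of $\Gal(H(y)/H)$ multiplies $y$ and $\varsigma(y)$ by the same root of unity. Take $\nu:=y/\varsigma(y)$.
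\end{proof}

Let $k$ be almost totally real with a real place, and let $k_0\subset k$ be totally real. Let $L/k_0$ be abelian with $L\cap k=k_0$. Put $K:=kL$, and assume that $\mu(K)=\mu(L)$. Identify $G:=\Gal(K/k)$ with $\Gal(L/k_0)$.

Let $S_0$ be a finite set of at least two places of $k_0$ containing the archimedean places and those ramified in $L$. Let $S$ consist of the places of $k$ above $S_0$. Write $\Ind_k^{k_0}\one=\one\oplus V$. Then
\begin{equation}\label{eq:factor}
 L_{k,S}(s,\chi)=L_{k_0,S_0}(s,\chi)\,L_{k_0,S_0}(s,V\otimes\chi).
\end{equation}
Complex conjugation at the place $v_0$ of $k_0$ below the complex place of $k$ has both eigenvalues $\pm1$ on $V$ when $[k:k_0]>2$, and then the last factor vanishes at $0$ by \cite[I.3.4]{Tate}. To cover $[k:k_0]=2$ as well, we require this vanishing only for odd characters, as a hypothesis.

\begin{lemma}\label{lem:stick}
Let $c\in G$ be complex conjugation at a real place of $k$, and suppose that $c\ne1$. Let $w$ lie above the complex place. Suppose that $\beta\in\cO_K^\times$ has absolute value $1$ above the real places of $k$, and that
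\[
 L_{k_0,S_0}(0,V\otimes\chi)=0,\qquad \cR_w(\beta,\chi)=-2L_{k_0,S_0}'(0,V\otimes\chi)
\]
whenever $\chi(c)=-1$. If $|S|\ge3$, then $(K/k,S)$ has a Stark unit at $w$.
\end{lemma}

\begin{proof}
Let $\Theta\in\Q[G]$ be the Stickelberger element, so that $\chi^{-1}(\Theta)=L_{k_0,S_0}(0,\chi)$. We have $(1+c)\Theta=0$ by \cite[I.3.4]{Tate}. By Cassou-Nogu\`es \cite{CN} and Deligne--Ribet \cite{DR}, $x\Theta\in\Z[G]$ whenever $x\in\Z[G]$ kills $\mu(L)$.

For such $x$, write $x\Theta=(1-c)y$ with $y\in\Z[G]$, and put $\beta(x):=\beta^y$. Since $\beta^{1+c}=1$, this is independent of $y$, and $x\mapsto\beta(x)$ is $\Z[G]$-linear. Let $\epsilon:=\beta(W_K)$. It satisfies (2). It satisfies (3) by Lemma~\ref{lem:abelian} with $\alpha_\sigma:=\beta(\sigma-n_\sigma)$.

If $\chi(c)=-1$, then \eqref{eq:factor} gives
\[
 \cR_w(\epsilon,\chi)=\tfrac12W_KL_{k_0,S_0}(0,\chi)\,\cR_w(\beta,\chi)=-W_KL_{k,S}'(0,\chi).
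\]
If $\chi(c)=1$, then $\cR_w(\epsilon,\chi)=0$. Also $L_{k,S}'(0,\chi)=0$, because $\chi$ is trivial at two archimedean places and $|S|\ge3$. This proves (1).
\end{proof}

\subsection{The relative theorem}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $c\in\Gal(L/k_0)$ be complex conjugation at $v_0$. There are two real places of $k$ above $v_0$. If $c=1$, they split in $K$ and we take $\epsilon=1$. So assume that $c\ne1$.

Write $k=k_0(\alpha_1)$, let $\alpha_1,\dots,\alpha_4$ be the conjugates of $\alpha_1$, and put $P:=k_0(\alpha_1,\alpha_2)$. This field contains $k$ and $M$. It is fixed by a transposition, so $P\cap k_0^\ab=k_0$. It follows that $K=kL$, that $\mu(K)=\mu(ML)=\mu(L)$, and that
\[
 \Gal(ML/F)=G\times\langle\varsigma\rangle,
\]
where $\varsigma$ generates $\Gal(ML/FL)$. Put $W:=W_L$.

\emph{Step 1. The $L$-functions.}
Let $\psi$ be the quadratic character of $M/F$. The permutation representation of $S_4$ on unordered pairs is the sum of $V$ and the permutation representation on partitions. So $V=\Ind_F^{k_0}\psi$. At a place of $S_F$ not above $S_0$, the character $\chi\psi$ is ramified. Hence
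\[
 L_{k_0,S_0}(s,V\otimes\chi)=L_{F,S_F}(s,\chi\psi),
\]
and this vanishes at $s=0$.

\emph{Step 2. A unit of $K$.}
Let $w$ be a place of $K$ above the complex place of $k$. Embed the Galois closure of $K/k_0$ in $\C$ by means of $w$. Name the four roots $1,2,3,4$ so that $w$ sends $\alpha_1$ to the root $1$ and complex conjugation acts as $(12)$.

The embeddings of $K$ over $v_0$ are the pairs $(i,\iota)$, where $i$ is a root and $\iota$ is an embedding of $L$ over $v_0$. Those of $ML$ are the pairs $(\{i,j\},\iota)$. Let $w$ correspond to $(1,\iota_0)$. The embedding $(\{1,3\},\iota_0)$ is complex on $F$. Let $\epsilon_F$ be a Stark unit for $(ML/F,S_F)$ at the corresponding place. By Lemma~\ref{lem:root}, $\epsilon_F^{1-\varsigma}=\nu^W$ for a unit $\nu$ of $ML$. Define
\[
 \beta:=\N_{PL/K}(\nu)\in\cO_K^\times .
\]

\emph{Step 3. Its logarithms.}
Let $\lambda_{ij}(\iota)$ be the value of $\log|\nu|^2$ at $(\{i,j\},\iota)$. We have three relations:
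\begin{itemize}
\item $\lambda_{ij}=-\lambda_{i'j'}$ for complementary pairs, since $\nu^{1+\varsigma}$ is a root of unity;
\item $\lambda_{12}=\lambda_{34}=0$ and $\lambda_{ij}(\bar\iota)=-\lambda_{ij}(\iota)$, since the embeddings $(\{1,2\},\iota)$ are real on $F$ with complex conjugation $c$, so that $\epsilon_F^{1+c}=1$;
\item $\lambda_{23}(\bar\iota)=\lambda_{13}(\iota)$, since these two embeddings are complex conjugate.
\end{itemize}
They give $\lambda_{13}=\lambda_{14}=-\lambda_{23}=-\lambda_{24}$.

The value of $\log|\beta|^2$ at $(i,\iota)$ is $\sum_{j\ne i}\lambda_{ij}(\iota)$. This is $2\lambda_{13}(\iota)$ for $i=1$, and it is $0$ for $i=3,4$. Above the other archimedean places of $k_0$, the field $F$ is real, so $\nu$ and $\beta$ have absolute value $1$ there. Thus $\beta$ has absolute value $1$ above every real place of $k$. Finally, condition (1) for $\epsilon_F$ gives
\[
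 \cR_w(\beta,\chi)=2\sum_{\sigma\in G}\chi(\sigma)\lambda_{13}(\iota_0\sigma)=-2L_{F,S_F}'(0,\chi\psi).
\]
By Step~1, Lemma~\ref{lem:stick} applies.
\end{proof}

\subsection{Cyclotomic extensions of quartic fields}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We have $K=kL$. If two archimedean places of $k$ split in $K$, take $\epsilon=1$. This happens if $k$ is totally imaginary. It also happens if a real place splits, because $L$ is then real. So we may assume that $k$ is almost totally real, that $L$ is imaginary, and that $w$ lies above the complex place. We may also assume that $S$ consists of the places above the set $\Sigma$ formed by $\infty$ and the primes ramified in $L$.

The Galois group of $k$ is a transitive subgroup of $S_4$ containing a transposition. So it is $S_4$ or dihedral of order $8$. In the first case, Theorem~\ref{thm:C} supplies the hypothesis of Theorem~\ref{thm:B} for $k_0=\Q$ and $S_0=\Sigma$, and we are done.

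In the dihedral case we use elliptic units. Now $k_0:=k\cap\Q^\ab$ is real quadratic and contained in $L$, and $V$ is the quadratic character $\psi$ of $k/k_0$. Let $S_0$ consist of the places of $k_0$ above $\Sigma$. The field $F:=\Q(\sqrt{\operatorname{disc}k})$ is imaginary quadratic, and $kF$ is the Galois closure of $k$. The field $H:=KF$ is abelian over both $k_0$ and $F$. So $A:=\Gal(H/k_0F)$ is central in $\Gal(H/\Q)$. We have $A=C\times\langle\varsigma\rangle$, where $C:=\Gal(H/kF)$ and $\varsigma$ generates the commutator subgroup $\Gal(H/LF)$, of order $2$.

Let $S_F$ consist of the places of $F$ that lie above $\Sigma$ or ramify in $H$. Let $w'\mid w$ be a place of $H$. By Stark \cite[Theorem~2]{Stark}, there is $\epsilon_F\in H^\times$ satisfying (1) and (3) for $(H/F,S_F)$ at $w'$. It is a unit unless $S_F$ has a single finite place. In that case it is an $S_F$-unit with equal valuations above that place \cite[IV.2]{Tate}. In both cases, Lemma~\ref{lem:root} gives a unit $\nu\in H$ with $\nu^{W_H}=\epsilon_F^{1-\varsigma}$. Put $\lambda(g):=\log|\nu^g|_{w'}$, so that $\lambda(g\varsigma)=-\lambda(g)$. For every character $\phi$ of $\Gal(H/F)$ with $\phi(\varsigma)=-1$, we get
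\begin{equation}\label{eq:dihedral}
 \sum_{g\in\Gal(H/F)}\phi(g)\lambda(g)=-2L_{F,S_F}'(0,\phi).
\end{equation}

Let $\chi$ be a character of $\Gal(LF/k_0)$. Then $\chi\psi(\varsigma)=-1$, so $\Ind_{k_0}^\Q(\chi\psi)$ is irreducible. It is therefore induced from each of the two extensions $\phi$ of $\chi\psi|_A$ to $\Gal(H/F)$. At a place of $S_F$ not above $\Sigma$, the inertia group is $\langle\varsigma\rangle$, so $\phi$ is ramified there. Hence both extensions satisfy $L_{F,S_F}(s,\phi)=L_{k_0,S_0}(s,\chi\psi)$. In particular, this function vanishes at $0$.

The two extensions differ by a sign outside $A$. Subtracting the two cases of \eqref{eq:dihedral}, for all $\chi$, shows that $\lambda(g)=0$ for $g\in\Gal(H/F)\setminus A$. Adding them gives
\[
 \sum_{g\in C}\chi(g)\lambda(g)=-L_{k_0,S_0}'(0,\chi\psi).
\]
The elements of $\Gal(H/F)\setminus A$ act nontrivially on $k_0$. So they carry $w'$ exactly to the places above the real places of $k$, and $\nu$ has absolute value $1$ at those places.

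Let $c\in\Gal(H/k)$ be complex conjugation at a real place. Then $\nu^c=\nu^{-1}$ and $\Gal(H/k)=C\times\langle c\rangle$. The unit $\beta:=\N_{H/K}(\nu)$ has absolute value $1$ above the real places of $k$. For each character $\chi$ of $G$ with $\chi(c)=-1$, it satisfies
\[
 \cR_w(\beta,\chi)=2\sum_{g\in C}\chi(g)\lambda(g)=-2L_{k_0,S_0}'(0,\chi\psi).
\]
Lemma~\ref{lem:stick} completes the proof.
\end{proof}

\end{document}
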